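\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\bz}{\mathbf z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}

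\keywords{Dynamical Mordell-Lang problem, intersections of orbits, polarized endomorphisms, jets}
\subjclass[2020]{Primary: 37P55. Secondary: 12H05, 14G05, 37P30.}

\begin{document}
\title[Orbits of polarized endomorphisms]{The dynamical Mordell-Lang problem for transcendental orbits of polarized endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\dots,f_r$ be polarized endomorphisms of normal complex projective varieties $X_1,\dots,X_r$, none of them postcritically finite or virtually fibred. Let $\alpha_i\in X_i(\C)$ have Zariski dense orbit, and assume that no triple $(X_i,f_i,\alpha_i)$ can be defined over $\overline\Q$. For every subvariety $V$ of $X_1\times\dots\times X_r$, we prove that the set of $(n_1,\dots,n_r)$ with $(f_1^{n_1}(\alpha_1),\dots,f_r^{n_r}(\alpha_r))\in V$ is a finite union of translates of subsemigroups of $\N_0^r$. In particular, these orbits satisfy the Dynamical Mordell-Lang Conjecture, with no restriction on dimensions. If two of them have infinite intersection, then the two maps have a common iterate. The condition on the maps holds on a dense Zariski open set of endomorphisms of $\bP^N$ of degree $d$, for all $N,d\ge2$. Our method shows more: no algebraic differential equation is satisfied by infinitely many points of such an orbit.
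\end{abstract}

\maketitle

\section{Introduction}

We write $\N_0$ for the set of non-negative integers and $f^n$ for the $n$-th iterate of a self-map $f$. The orbit of a point $\alpha$ is $\{f^n(\alpha):n\in\N_0\}$. A point or a subvariety is preperiodic if it has finitely many images under the iterates of $f$. All fields have characteristic $0$ unless we say otherwise.

Let $f$ be an endomorphism of a complex variety $X$. According to the Dynamical Mordell-Lang Conjecture \cite{GT09,BGT16}, the times at which an orbit visits a closed subvariety form a finite union of arithmetic progressions. Equivalently, a Zariski dense orbit should meet each proper closed subvariety in a finite set. The conjecture holds for \'etale maps \cite{Bel06,BGT10} and for endomorphisms of $\mathbb A^2$ \cite{Xie17}. The proof for \'etale maps interpolates the orbit by $p$-adic analytic functions, and ramification is the obstacle to extending it.

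The version of the problem with several maps is harder still. Ghioca and Nguyen \cite{GN} singled out the following case, and settled it, under a condition on eigenvalues, for affine maps and for self-maps of semiabelian varieties.

\begin{question}[\cite{GN}]\label{question}
Let $f_1,\dots,f_r$ be endomorphisms of $X$, and let $\alpha_i$ be a point which is not preperiodic for $f_i$. When is
$\{(n_1,\dots,n_r)\in\N_0^r:f_1^{n_1}(\alpha_1)=\dots=f_r^{n_r}(\alpha_r)\}$
a finite union of sets $\boldsymbol\ell+\N_0\mathbf v$ with $\boldsymbol\ell,\mathbf v\in\N_0^r$?
\end{question}

\emph{We treat both problems for ramified maps in arbitrary dimension, provided that the orbits are not defined over $\overline\Q$.}

A \emph{polarized endomorphism} is an endomorphism $f$ of a normal projective variety $X$ of positive dimension such that $f^*L\cong L^{\otimes d}$ for some ample $L$ and some $d\ge2$. It is \emph{postcritically finite} if every prime divisor along which it ramifies is preperiodic. It is \emph{virtually fibred} if some iterate lifts to a generically finite cover of $X$ and there preserves a rational fibration whose base and fibres have positive dimension. We call $f$ \emph{exceptional} if it has one of these two properties. The orbit of $\alpha\in X(\C)$ is \emph{transcendental} if $(X,f,\alpha)$ has no model over $\overline\Q$.

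\begin{theorem}\label{main}
For $1\le i\le r$, let $f_i$ be a non-exceptional polarized endomorphism of a complex variety $X_i$, and let $\alpha_i\in X_i(\C)$ have a Zariski dense transcendental orbit. For every closed subvariety $V\subseteq X_1\times\dots\times X_r$, the set
$$S:=\{(n_1,\dots,n_r)\in\N_0^r:(f_1^{n_1}(\alpha_1),\dots,f_r^{n_r}(\alpha_r))\in V\}$$
is a finite union of sets $\boldsymbol\ell+\N_0\mathbf v_1+\dots+\N_0\mathbf v_s$, where $\boldsymbol\ell\in\N_0^r$ and the vectors $\mathbf v_1,\dots,\mathbf v_s\in\N_0^r$ have disjoint supports. Moreover:
\begin{itemize}
\item[(a)] Each of these orbits meets each proper closed subvariety of $X_i$ in a finite set.
\item[(b)] If $X_1=\dots=X_r$ and $r\ge2$, then the set in Question~\ref{question} has the form required there. It is finite unless $f_1,\dots,f_r$ have a common iterate.
\end{itemize}
\end{theorem}

For all $N,d\ge2$, the non-exceptional maps include a dense Zariski open set of endomorphisms of $\bP^N$ of degree $d$ (Proposition~\ref{prop:general}). A single transcendental parameter suffices. For instance, the map may have rational coefficients and the point may lie in $\bP^N(\Q(\pi))$.

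\begin{remark}
An arbitrary infinite orbit of a polarized endomorphism gives dense orbits on the normalized periodic components of its closure. By part (a), a counterexample to the Dynamical Mordell-Lang Conjecture among polarized endomorphisms would give a dense orbit which is defined over $\overline\Q$ or belongs to an exceptional map. We do not settle these remaining cases.
\end{remark}

The closest earlier result to part (a) is due to Fakhruddin \cite{Fak14}. It concerns the generic endomorphism of $\bP^N$, whose coefficients are algebraically independent. For recent results in which the subvariety is a curve, see \cite{XYZ,YZ}. Part (b) is a higher-dimensional form of the theorem of Ghioca, Tucker and Zieve on polynomials \cite{GTZ08,GTZ12}, which has just been extended to all rational functions \cite{Rat}. Related results for two maps, on the line and on the plane, appear in \cite{ZhG,ZhY}. Proofs of the Bombieri-Lang conjecture have recently been announced (see the introduction of \cite{Ent}); our arguments do not use that conjecture.

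Theorem~\ref{main} comes from a statement about differential equations. Let $\kk$ be a countable algebraically closed field, and let $K$ be the algebraic closure of $\kk(t)$, with the derivation $d/dt$ and the usual Weil height. A set of points is \emph{Kolchin closed} if it is locally defined by polynomial equations over $K$ in the coordinates and their derivatives.

\begin{theorem}\label{differential}
For $1\le i\le r$, let $f_i$ be a non-exceptional polarized endomorphism of a $K$-variety $X_i$. Let $\alpha_i\in X_i(K)$ have Zariski dense orbit and positive canonical height. Consider a sequence of points $(f_1^{n_1}(\alpha_1),\dots,f_r^{n_r}(\alpha_r))$ along which every $n_i$ tends to infinity, and suppose that it lies in a proper Kolchin closed subset of $\prod X_i$.

Then there are $i\ne i'$, integers $c,c'\ge1$, and an irreducible $W\subset X_i\times X_{i'}$ with $(f_i^c\times f_{i'}^{c'})(W)=W$, which is dominant and generically finite over both factors and contains the projections of infinitely many terms of the sequence. In particular, every infinite subset of one orbit is Kolchin dense.
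\end{theorem}

\begin{example}
Neither kind of exceptional map can be admitted in Theorem~\ref{differential}. The orbit of $t$ under $z\mapsto z^2$ satisfies $(tz'/z)'=0$. If $f$ is a rational function over $\kk$ and $c\in\kk$, the orbit of $(t,c)$ under $f\times f$ satisfies $z_2'=0$.
\end{example}

Here is the idea of the proof when $r=1$. A point of the orbit is a curve. If $f^{n-j}(\alpha)$ crosses the critical locus, then $f^n(\alpha)$ is tangent to a postcritical divisor. We show that a differential equation satisfied by infinitely many points $f^n(\alpha)$ must itself force these tangencies. They are therefore inherited by the conjugates of $f^{n-j}(\alpha)$. A bound for greatest common divisors shows that tangencies arise only from ramification. Hence the conjugates all cross one fixed divisor at the same places, and a determinant formed from them has too many zeros.

The use of jets for Mordell-Lang problems follows Buium \cite{Bui92}. The count in Lemma~\ref{lem:small} is in the spirit of Green and Griffiths \cite{GG80}. Lemma~\ref{lem:gcd} adapts a method of Yamanoi for abelian varieties \cite{Yam04}, together with Steinmetz's device for moving targets \cite{Ste86}. The last step uses a filtration as in Corvaja and Zannier \cite{CZ02} and Borel's Wronskian argument.

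Section~\ref{sec:prelim} collects classical results and rules out differential equations which are invariant under the map. Theorem~\ref{differential} is proved in Section~\ref{sec:differential}. In Section~\ref{sec:main} we deduce Theorem~\ref{main} and give a criterion for a map to be non-exceptional.

Characteristic $0$ is essential for Theorem~\ref{differential}. If $f$ is defined over $\mathbb F_p$, the whole orbit of $t^p$ satisfies $z'=0$.

\section{Some results on differential equations and ramification}\label{sec:prelim}

In this section $K$ is as in Theorem~\ref{differential}, or else $K=\kk$ with the zero derivation.

\subsection{Some classical results}\label{subsec:classical}
Our reference for differential algebra is \cite{Kol73}. Let $P$ be a point of a $K$-variety $X$ in a differential field containing $K$. Its \emph{$p$-jet} consists of its affine coordinates and their derivatives of order at most $p$. This is a point of the prolongation $J_pX$. The points of $J_pX$ in a field $\kappa\supseteq K$ are the \emph{arcs of order $p$}, that is, the $\kappa[\epsilon]/(\epsilon^{p+1})$-points of $X$, where $K$ acts by Taylor expansion.

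The \emph{locus} of $P$ is the sequence of Zariski closures over $K$ of its jets. By the Ritt-Raudenbush theorem, there are only countably many loci. We call $P$ \emph{differentially generic} if the differential field $K\langle P\rangle$ has differential transcendence degree $\dim X$ over $K$. Equivalently, $P$ lies in no proper Kolchin closed subset. The constants of $K\langle P\rangle$ are then those of $K$.

Let $E\supseteq K$ be a differential subfield. If a differential polynomial over $E$ of order $p$ vanishes at $P$, its partial derivatives in the variables of order $p$ form a covector at $P$. The common kernel of all these covectors is the \emph{symbol} of $P$ over $E$. Its dimension is the differential transcendence degree of $E\langle P\rangle/E$. For large $p$, the derivative $P^{(p+1)}$ is a generic point, over the field generated by $E$ and the $p$-jet, of an affine space whose direction is the symbol.

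\begin{theorem}[Jouanolou's theorem for Pfaff systems, {\cite[Theorem~1.1]{CMS}}]\label{thm:Jouanolou}
If finitely many rational vector fields on a $\kk$-variety have infinitely many common invariant prime divisors, then they have a common non-constant rational first integral.
\end{theorem}

\begin{theorem}[Bogomolov-McQuillan, see {\cite[Theorem~1]{KST07}}]\label{thm:BM}
Let $C$ be a complete curve in the smooth locus of a normal projective variety. If a foliation is regular along $C$ and ample on $C$, then its leaves through the points of $C$ are algebraic.
\end{theorem}

A non-zero finite-dimensional $K$-subspace $M$ of a finitely generated field defines a base point free divisor class on a suitable projective model. We denote this class by $M$ as well. Products of subspaces correspond to sums of classes. We write $A\preceq B$ if $B-A$ is $\Q$-linearly equivalent to an effective divisor on some model. Intersection numbers of nef classes are monotone for $\preceq$. If $gM\subseteq M'$ with $g\neq0$, then $M\preceq M'$. If $g$ is a root of a non-zero polynomial with coefficients in $M$, then $\operatorname{span}(1,g)\preceq M$. For nef classes in dimension $n$, Siu's criterion \cite[Theorem~2.2.15]{Laz04} gives
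\begin{equation}\label{eq:Siu}
B^n>n\,B^{n-1}\cdot A\quad\Longrightarrow\quad A\preceq B.
\end{equation}

\subsection{Some consequences}\label{subsec:consequences}
Let $f$ be a non-exceptional polarized endomorphism of $X$, with $f^*L\cong L^{\otimes d}$ and $N=\dim X$. A prime divisor is \emph{critical} if $f$ ramifies along it. It is \emph{postcritical} if it is the image of a critical divisor under some $f^m$ with $m\ge1$.

Among the finitely many critical divisors which are not preperiodic, at least one is not postcritical. Fix such a divisor $R$ and put $\Gamma_i=f^i(R)$. Only finitely many critical divisors have orbits which join that of $R$. So there is an $i_0$ such that, for $i>i_0$, no critical divisor maps onto $\Gamma_i$ under $f$, and $\Gamma_{i-1}$ is the only postcritical divisor which does. Let $e\ge2$ be the ramification index of $f^i$ along $R$ for $i>i_0$; it does not depend on $i$.

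Let $\Gamma$ be a component of $f^{-s}(R)$, and let $F=f^m$ with $m>s+i_0$. Near a general point of $\Gamma$ we have, in \'etale coordinates,
\begin{equation}\label{eq:local}
F(z,u)=(z,u^e),\qquad \Gamma=\{u=0\}.
\end{equation}
Along $\Gamma$, the kernel of $dF$ is the line $\fk$ spanned by $\partial/\partial u$. It equals $\ker df^{s+1}$.

\begin{lemma}\label{lem:crossing}
Let $\xi$ be an arc of order $p+e$ which is transversal to $\Gamma$ at a general point. Then $F\circ\xi$ determines $\xi$ to order $p$, up to finitely many choices.

Let also $\cS$ be an arc of order $p'+e\le p+e$ of tangent subspaces along $\xi$, with $\fk\not\subset\cS(0)$. Then $dF(\cS)$ is an arc of subspaces, and together with $F\circ\xi$ it determines $\cS$ to order $p'$, up to finitely many choices.
\end{lemma}

\begin{proof}
There are finitely many choices for $\xi(0)$. Along $\xi$ we have $u=\epsilon u_1$ with $u_1$ a unit, and $u^e$ determines $u_1$ to order $p$ up to a root of unity. The space $\cS$ is a graph over a subspace of the $z$-directions. The map $dF$ preserves these directions and multiplies the last component by $e\epsilon^{e-1}u_1^{e-1}$. We recover that component by division.
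\end{proof}

\begin{proposition}\label{prop:kernel}
Let $z:\cU\to X$ be a dominant morphism of varieties, and let $\cS$ be a proper subspace of $T_zX$ at the generic point of $\cU$. Suppose that $(z,\cS)$ and $(f^p(z),df^p\cS)$ have the same Zariski closure for some $p\ge1$. After shrinking $\cU$, there is no $s\ge0$ and no component of $z^{-1}f^{-s}(R)$ along which $\fk\subset\cS$.
\end{proposition}

\begin{proof}
Let $\cK$ be the largest subspace of $\cS$ defined over the algebraic closure of $K(z)$. Let $X'$ be the normalization of $X$ in $K(z,\cK)$. By hypothesis, $f^p$ lifts to a polarized endomorphism $f'$ of $X'$ which preserves the distribution $\cK$. The kernel $\cC$ of the bracket form $\cK\times\cK\to T_{X'}/\cK$ is an invariant foliation of rank less than $N$.

The space $\cK$ is the intersection of the spaces $\cS$ over a geometric component of the generic fibre of $z$. Shrink $\cU$ so that $z$ is smooth and the same description holds on every component of every fibre. We also require $\cU$ to map into an open subset of $X'$ on which $X'\to X$ is \'etale and the bracket form has constant rank. A component as in the statement then gives a divisor $\Gamma'$ of $X'$, meeting this open subset, along which $\fk\subset\cK$.

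Let $F$ be a high iterate of $f'$. Since $R$ is not preperiodic, $X'\to X$ is generically \'etale along $F(\Gamma')$, so $F$ has the form \eqref{eq:local} along $\Gamma'$. If $\cK$ were tangent to $F(\Gamma')$, its pullback $\cK$ would be tangent to $\Gamma'$ and could not contain $\fk$. Thus $F$ is transversal to $\cK$, and a frame $(\omega_i)$ of the annihilator of $\cK$ pulls back to a frame. The forms $F^*d\omega_i$ are killed by $\fk$. Hence $\fk\subset\cC$ along $\Gamma'$.

It follows that $\cC\ne0$ and that $\det\cC\to F^*\det\cC$ vanishes along $\Gamma'$. Pullback by $F$ multiplies degrees of divisors by a number greater than $1$, so $\deg\cC>0$. Let $\cC^+\neq0$ be the positive part of the Harder-Narasimhan filtration of $\cC$. Comparing slopes, it is closed under brackets and invariant under $f'$. By the Mehta-Ramanathan theorem, it is ample on a general complete intersection curve. Its general leaves are algebraic by Theorem~\ref{thm:BM}. So $f$ is virtually fibred, a contradiction.
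\end{proof}

\begin{proposition}\label{prop:invariant}
Let $z$ be a Zariski generic point of $X$ in a differential field, having the same locus as $f^p(z)$ for some $p\ge1$. Then either $z$ is differentially generic, or $K\langle z\rangle$ contains $N$ constants which are algebraic over $K(z)$ and algebraically independent over $K$.
\end{proposition}

\begin{proof}
Suppose that $z$ is not differentially generic, so that its symbol $\cS$ is proper. Let $Z^q$ be the closure of its $q$-jet. Take $q$ large and a dense open $\cU\subset Z^q$ over which the higher $Z^{q'}$ are iterated affine bundles with direction $\cS$. Shrink $\cU$ as in Proposition~\ref{prop:kernel}.

We claim that infinitely many prime divisors of $X$ are dominated by divisors of $Z^{q+e}$ consisting of arcs tangent to them. For large $s$, take a component of the preimage of $f^{-s}(R)$ in $\cU$. It dominates a divisor $\Gamma$; let $E$ be its preimage in $Z^{q+e}$. If the arcs in $E$ are tangent to $\Gamma$ for all large $s$, the claim holds. Otherwise fix $s$ such that the general arc in $E$ is transversal, and let $F=f^m$ with $m$ a large multiple of $p$. By Lemma~\ref{lem:crossing}, the image of a general arc in $E$ determines it to order $q$, up to finitely many choices. It then determines the remaining coefficients one at a time, because $dF$ is injective on $\cS$. So the image of $E$ is a divisor of $Z^{q+e}$. Its arcs are tangent to $\Gamma_{m-s}$, and the claim follows by varying $m$.

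Let $X'$ be the normalization of $X$ in the algebraic closure of $K(z)$ in $K\langle z\rangle$. Write the derivation on $K(X')$ as a finite sum $\sum\varphi_i\partial_i$, where the $\partial_i$ are $\kk$-derivations of $K(X')$ and the $\varphi_i\in K(Z^{q+e})$ are linearly independent over $K(X')$. The general fibre of $Z^{q+e}\dashrightarrow X'$ is irreducible, and the $\varphi_i$ stay independent on it. By the claim, infinitely many divisors of $X'$ are therefore invariant under every $\partial_i$. Descend $X'$ to a finite extension of $\kk(t)$ if $K\ne\kk$, and apply Theorem~\ref{thm:Jouanolou} to a model over $\kk$. We find that $K(X')$ contains a constant outside $\kk$.

The subfield of $K(X')$ generated by $K$ and the constants is stable under the lift of $f^p$. Since $f$ is not virtually fibred, it has transcendence degree $N$.
\end{proof}

We call two subvarieties, defined over an extension of $K$, \emph{conjugate} if their Chow points have the same Zariski closure over $K$.

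\begin{corollary}\label{cor:family}
Let $Y$ be a pure-dimensional subvariety of $X$ over an algebraically closed extension of $K$, no component of which lies in a proper $K$-subvariety. If $f^p(Y)$ is conjugate to $Y$ for some $p\ge1$, then $\dim Y$ is $0$ or $N$.
\end{corollary}

\begin{proof}
After increasing $p$, we may assume that $Y$ is irreducible. Give $K$ and a field of definition of $Y$ the zero derivation, and let $z$ be a differentially generic point of $Y$. Then $z$ and $f^p(z)$ have the same locus over $K$. The two alternatives of Proposition~\ref{prop:invariant} give $\dim Y=N$ and $\dim Y=0$ respectively.
\end{proof}

\section{Proof of Theorem~\ref{differential}}\label{sec:differential}

Embed each $X_i$ in a projective space so that $f_i$ is given by forms of degree $d_i\ge2$ with no common zero on $X_i$. All the data are defined over a finite extension $K_1$ of $\kk(t)$.

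\subsection{Some reductions}\label{subsec:reductions}
Take a non-principal ultrafilter on the index set of the sequence, and let $K^*$ be the ultrapower of $K$. The sequence defines a point $y$ of $\prod X_i$ over $K^*$ which is not differentially generic. After dropping some factors, we may assume that its projection to every proper subproduct is differentially generic.

For a finite-dimensional subspace $M\subset K^*$, let $h(M)$ be the ultralimit of the projective height of a basis, divided by $\max_i d_i^{n_i}$. On the fields considered below, $h$ is finite, additive and monotone for $\preceq$, by Weil's height machine. Call the $i$-th factor \emph{large} if the $i$-th coordinate of $y$ has positive height. At least one factor is large.

For real $\lambda\ge0$, let $y(\lambda)$ be obtained by replacing $n_i$ with $n_i-\lfloor\lambda/\log d_i\rfloor$ in each large factor. The hyperplane class of a large coordinate of $y$ becomes divisible by $d_i^{\lfloor\lambda/\log d_i\rfloor}$ in $K(y(\lambda))$. Intersecting with a fixed ample class of $K(y)$ gives $[K(y(\lambda)):K(y)]\gg\exp(\lambda)$. The same bound holds for $[K\langle y(\lambda)\rangle:K\langle y\rangle]$, because the algebraic closure of $K(y)$ in $K\langle y\rangle$ is a finite extension. Each jump of the fields $K\langle y(\lambda)\rangle$ has bounded degree. So there is a large factor which enlarges the field at a set of its steps of positive upper density.

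Call this factor $(X,f)$, put $d=d_i$ for it, and use the notation of Subsection~\ref{subsec:consequences}. Put
$$y_j:=y(j\log d)=(x_j,v_j),\qquad \cF_j:=K\langle y_j\rangle\qquad(j\in\N_0).$$
Here $x_j\in X(K^*)$, and $v_j$ collects the other coordinates, if there are any. We have $f(x_{j+1})=x_j$, and
\begin{equation}\label{eq:density}
\{j:x_{j+1}\notin\cF_j\}\quad\text{has positive upper density.}
\end{equation}

Let $\cS_j$ be the symbol of $x_j$ over $K\langle v_j\rangle$. Since $v_j$ is differentially generic, $\cS_j$ has dimension less than $N$. Let $\Lambda_j$ be the Pl\"ucker point of the projective linear subspace through $x_j$ with direction $\cS_j$. It is defined over $K_1\langle y_j\rangle$. Let $\rho$ be the differential transcendence degree of $\cF_0/K$.

Fix an integer $o$ larger than the order in $v_0$ of finitely many equations defining $\cS_0$. Let $\cF_j^k$ be generated over $K$ by the $k$-jet of $x_j$ and the $(k+o)$-jet of $v_j$. Then $\cF^k_j=\cF_0^k(y_j)$. There is a $k_0$ such that $\Lambda_j$ is defined over $\cF_j^{k_0}$ and, for $k\ge k_0$, the vector
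\begin{equation}\label{eq:top}
\xi_j^{k+1}:=(x_j^{(k+1)},v_j^{(k+o+1)})
\end{equation}
is a generic point over $\cF_j^k$ of a $\rho$-dimensional affine space with direction $\cS_j\oplus T_{v_j}$. Indeed, for $j=0$ we differentiate the equations and compare transcendence degrees. The general case follows from \eqref{eq:linear} below. In particular, $[\cF_j^k:\cF_0^k]=[\cF_j:\cF_0]$ for $k\ge k_0$.

From now on $k\ge k_0$. The \emph{jet of order $k$ at level $j$} consists of the $k$-jet of $x_j$, the $(k+o)$-jet of $v_j$ and the $(k-k_0)$-jet of $\Lambda_j$. Constants may depend on the orders of jets and on other fixed parameters. They never depend on the levels $j,J,l$ or on a valuation.

\subsection{Comparing jets at different levels}
For a projective point $P=[p_0:\dots:p_M]$, put
$$A^k(P):=\operatorname{span}\{p_b^{k+1}(p_c/p_b)^{(s)}:0\le b,c\le M,\ 0\le s\le k\}.$$
Up to a common factor, this space depends only on the $k$-jet of $P$. In any standard chart, it contains $1$ and the coordinates of the jet, and it consists of polynomials of degree at most $k+1$ in them.

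Let $H_j$ be the sum of the hyperplane classes of the large coordinates of $y_j$, and put $H=H_0$. Then $H_j$ lies between two fixed positive multiples of $d^{-j}H$. Let $A_j^k$ be the sum of $H_j$, $A^k(x_j)$, $A^{k-k_0}(\Lambda_j)$ and the classes $A^{k+o}$ of the coordinates of $v_j$.

Valuations will be trivial on $K$, and a bar denotes reduction. For a subspace $M$, we let $\nu(M)$ be the least valuation of its elements. We define $\bar M$ by first dividing $M$ by an element of least valuation. A jet is \emph{integral} if it is integral in some standard charts.

Only finitely many iterates of $f_i$ occur in the maps $y_{j+1}\mapsto y_j$. Partition each large $X_i$ into finitely many smooth irreducible locally closed strata, so that the reduced preimage of each stratum under each of these iterates is \'etale over it. We may assume that the open stratum of $X$ meets every prime divisor which is not the image of a critical divisor under $f$. A valuation is \emph{regular from $j$ to $J$} if, for $j\le j'<J$, each large coordinate of $y_{j'}$ lies in the same stratum as its reduction.

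\begin{lemma}\label{lem:compare}
Let $\nu$ be regular from $j$ to $J$. The jet of order $k$ is integral at level $j$ if and only if it is integral at level $J$. In that case
$$\bar A_J^k\preceq C\bar A_j^k,\qquad \bar A_j^k\preceq C(\bar A_J^k+d^{-j}\bar H).$$
In particular, taking $\nu$ trivial, these inequalities hold without the bars.
\end{lemma}

\begin{proof}
The argument treats each factor separately, and there is nothing to prove for those which are not large. Use charts containing the reductions. The point $y_j$ is given by forms of degree $O(d^{J-j})$ in $y_J$, and $\cS_j$ is the image of $\cS_J$ under their differential.

Conversely, differentiate the relation between $y_{j'+1}$ and $y_{j'}$, together with the equations of the preimage of the stratum. This gives a linear system for $y'_{j'+1}$ whose matrix stays injective after reduction. Cramer's rule solves it by formulas from a finite list. Composing these formulas and summing a geometric series of degrees, we obtain
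\begin{equation}\label{eq:linear}
y_J'=Uy_j'+U_0,\qquad \cS_J=U\cS_j.
\end{equation}
The entries of $U$ and $U_0$ are rational functions of $y_J$ of degree $O(d^{J-j})$, with a common denominator which is a unit at $\nu$.

Differentiate the formulas in both directions a bounded number of times. The jet at either level becomes a rational expression of bounded degree in the jet at the other level. Its coefficients are polynomials of degree $O(d^{J-j})$ in the large coordinates of $y_J$, and its denominators are units. These polynomials span a class $\preceq Cd^{-j}H$, and likewise after reduction. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:small}
For each $k$, we have $h(A_J^k)\to0$ as $J\to\infty$.
\end{lemma}

\begin{proof}
Outside a fixed finite set of places of $K_1$, differentiation creates no pole and raises the order of a pole by one. At the remaining places it lowers valuations by a bounded amount. Hence $h(A^k(P))\ll h(P)$ for points $P$ over the ultrapower of $K_1$. Since $h(y_J)\ll d^{-J}$, it suffices to prove that $h(\Lambda_J)\to0$.

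Give a derivative of order $s$ the weight $s$. Let $B_j^m$ be the span of the monomials of weight at most $m$ in the derivatives of positive order of $y_j$. The same count of poles gives $h(B_J^m)\ll md^{-J}$. Let $P_\rho(m)$ be the number of such monomials in $\rho$ independent variables. By the asymptotics of partitions, $\log P_\rho(m)=(\pi\sqrt{2\rho/3}+o(1))\sqrt m$.

Choose $\rho$ coordinates $\zeta$ of $\xi_0^{k_0+1}$ which parametrize its affine space. There is a finitely generated subring of $\cF_0^{k_0}$, containing the jet of order $k_0$, whose generators have derivatives affine-linear in $\zeta$ with coefficients in that ring. Repeated differentiation gives $\dim B_0^m\le (m+2)^CP_\rho(m)$. Repeated differentiation of \eqref{eq:linear} shows that, up to a common denominator, $B_J^m$ lies in the product of $B_0^m$ with the polynomials of degree at most $Cmd^J$ in $y_J$. Here $C$ is independent of $m$. Thus
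$$\dim B_J^m\le (2md^J)^{C'}P_\rho(m).$$
For $m=\lceil d^{J/2}\rceil$ and large $J$, this is less than $P_{\rho+1}(m)$.

Choose coordinates of $x_J$ which restrict to a basis of the dual of $\cS_J$, and coordinates of $v_J$ which form a transcendence basis. Add any further coordinate of $x_J$. The derivatives of these $\rho+1$ elements satisfy a non-zero relation of weight at most $m$; take one of least degree. It involves $x_J$, since $v_J$ is differentially generic. By minimality, its partial derivatives in the derivatives of $x_J$ of highest order give a non-zero covector. This covector kills $\cS_J$ and has entries in $B_J^m$. It must involve the added coordinate. These covectors therefore cut out $\cS_J$, and $h(\Lambda_J)\ll d^{-J/2}$.
\end{proof}

\subsection{A second height}
We now replace $h$ by a height built from intersection numbers, which will let us compare conjugate places. Let $n_k$ be the transcendence degree of $\cF_0^k$. All intersection numbers on $\cF_J^k$ and on its residue fields are divided by $[\cF_J:\cF_0]$. Let $H_X$ be the hyperplane class of $x_0$, so that $x_j$ has class $d^{-j}H_X$.

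\begin{lemma}\label{lem:theta}
There is an integer $a\ge1$ such that, for every sufficiently large $k$, the curve classes $\theta_J^k:=H^{a-1}(A_J^k)^{n_k-a}$ satisfy
$$H\cdot\theta_J^k\ll1,\qquad H_X\cdot\theta_J^k\gg1,\qquad A_J^k\cdot\theta_J^k\ll d^{-J}\qquad(J\to\infty).$$
\end{lemma}

\begin{proof}
Write $n=n_k$, $A_J=A_J^k$ and $u_b(J)=H^bA_J^{n-b}$. By Lemma~\ref{lem:compare}, we have $u_b(J)\ll u_b(j)$ for $J\ge j$. So $u_b$ is bounded, and it either tends to $0$ or is bounded away from $0$. The latter holds for some $b$, since $A_0\preceq C(A_J+H)$. Let $a(k)$ be the least such $b$. Intersecting with the $\rho$-th power of the class of $(1,\xi_J^{k+1})$ shows that $a(k+1)\le a(k)$. Let $a$ be the eventual value, and take $k$ with $a(k)=a$.

Put $B=A_J+\varepsilon H$ with $\varepsilon>0$ rational. For $J$ large in terms of $\varepsilon$, we have $B^n\gg\varepsilon^a$, and $h(B)\ll\varepsilon$ by Lemma~\ref{lem:small}. Since $h(H_X)>0$, \eqref{eq:Siu} gives $B^{n-1}\cdot H_X\gg\varepsilon^{a-1}$. On the other hand,
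$$B^{n-1}\cdot H_X\ll\varepsilon^a+\varepsilon^{a-1}H_X\cdot\theta_J^k+o(1),$$
where the middle term is absent if $a=0$. Fixing a small $\varepsilon$, we get $a\ge1$ and $H_X\cdot\theta_J^k\gg1$.

Finally, Lemma~\ref{lem:compare} gives $u_{a-1}(J)\ll u_{a-1}(J')+d^{-J}$ for $J'\ge J$. Let $J'\to\infty$.
\end{proof}

From now on $k$ is any integer as in Lemma~\ref{lem:theta}. For a $\Z$-valued divisorial valuation $\nu$ of $\cF_J^k$ and $j\le J$, put
$$w_j^k(\nu):=\bar H^{a-1}(\bar A_j^k)^{n_k-a}\ge0.$$
This is the degree of $\theta_j^k$ on the corresponding prime divisor. For $0\ne g\in M\subset\cF_J^k$ we have
\begin{equation}\label{eq:product}
\sum_\nu w_j^k(\nu)\,(\nu(g)-\nu(M))=M\cdot\theta_j^k.
\end{equation}
The same holds over finite extensions of $\cF_J^k$. We write $w=w_J^k$.

Extend $\nu$ to $\cF_J$ one order at a time, as follows. The projective closure of the affine space containing $\xi_J^{p+1}$ reduces to a linear space, and we take the Gauss valuation at its generic point. Put $\Xi^p=\operatorname{span}(1,\xi_J^p)$. For $M\subset\cF_J^p$, define
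$$\fh(M):=M\cdot\theta_J^k\cdot(\Xi^{k+1})^\rho\cdots(\Xi^p)^\rho.$$
This does not depend on $p$, and the extended valuation still has degree $w(\nu)$ for this curve class. Hence
\begin{equation}\label{eq:Liouville}
\sum_\nu w(\nu)(\nu(g)-\nu(M))\le\fh(M)\qquad(0\ne g\in M\subset\cF_J).
\end{equation}
Lemma~\ref{lem:theta} at order $p$ gives $\fh(A_J^p)\ll d^{-J}$. With Lemma~\ref{lem:compare}, we obtain
\begin{equation}\label{eq:sizes}
\fh(A_j^p)\ll d^{-j}\quad(j\le J),\qquad \fh(H)\ll1,\qquad\fh(H_X)\gg1.
\end{equation}

For $w(\nu)>0$, let $\tau(\nu)$ be the least integer $\tau\ge0$ such that $\nu(g')\ge\nu(g)-\tau$ for all $g\in\cF_J^k$. We measure sets of valuations by $\mu(\nu):=w(\nu)\tau(\nu)$.

\begin{lemma}\label{lem:places}
Fix $p\ge k$.
\begin{itemize}
\item[(a)] Outside a set of measure $O(d^{-J})$, the jet of order $p+1$ at level $J$ is integral, and every extension of $\nu$ satisfies
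\begin{equation}\label{eq:derivative}
\nu(g')=\nu(g)-\tau(\nu)
\end{equation}
for all non-zero $g$ algebraic over $\cF_J^p$ with $\nu(g)\ne0$.
\item[(b)] Let $j\le J$, and let $g\ne0$ be a polynomial of bounded degree in the jet of order $p$ at level $j$, in given charts. Outside a set of measure $O(d^{-j})$, this jet is integral in these charts and $\bar g\ne0$. In particular, the valuations which are not regular from $j$ to $J$ have measure $O(d^{-j})$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix charts at level $J$, and let $\beta_p\ge0$ be the largest order of a pole in the jet of order $p$. Then $\sum_\nu w(\nu)\beta_p\ll d^{-J}$ by \eqref{eq:Liouville} and \eqref{eq:sizes}.

Since $w(\nu)>0$, the residue field of $\cF_J^p$ has a transcendence basis represented by ratios $z_i$ of elements of least valuation in one of the spaces $A_J^k,\Xi^{k+1},\dots,\Xi^p$. These spaces contain $1$, so $\nu(z_i')\ge-C\beta_{p+1}$, where we take $C\ge1$. Let $\varpi\in\cF_J^k$ be a uniformizer. On the algebraic closure of $\cF_J^p$, the derivation equals
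$$\delta+\sum z_i'\,\frac{\partial}{\partial z_i}+\varpi'\frac{\partial}{\partial\varpi},$$
where $\delta$ extends $d/dt$ and kills $\varpi$ and the $z_i$. By Puiseux expansion, $\delta$ and $\partial/\partial z_i$ do not lower valuations. The operator $\partial/\partial\varpi$ lowers them by at most one, and lowers non-zero valuations by exactly one.

Put $\tau_0=1-\nu(\varpi')$. Then $\tau\le\max(\tau_0,C\beta_{p+1})$. If $\tau_0>C\beta_{p+1}$, then $\tau=\tau_0$ and \eqref{eq:derivative} holds. This settles the valuations with $\beta_{p+1}=0$ and $\tau>0$. If $\beta_{p+1}>0$, apply the same facts at order $p+1$ to a coordinate with a pole. They give $\tau\ll\beta_{p+2}$, so these valuations have measure $O(d^{-J})$.

(b) Apply (a) at order $p+1$. If a coordinate of the jet of order $p+1$ at level $j$ has a pole, its derivative has a pole of order greater than $\tau$. If there is no such pole and $\nu(g)>0$, then $\nu(g)\ge\tau$, because $g'$ is integral. Both sets have measure $O(d^{-j})$ by \eqref{eq:Liouville} and \eqref{eq:sizes}. For the last assertion, take for $g$ an equation of the boundary of a stratum at each level from $j$ to $J$, and sum.
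\end{proof}

\subsection{Passing to the limit}
We work at levels $l+s$, with $s\in\Z$ fixed, $l\to\infty$ along a non-principal ultrafilter $\omega$, and $J=2l$. Let $\Omega$ be the ultrapower of $K^*$ along $\omega$. We define three objects over $\Omega$.
\begin{itemize}
\item The point $z_s$ is given by the points $x_{l+s}$.
\item The tuple $\bz_s$ is given by the large coordinates of $y_{l+s}$ together with $\Lambda_{l+s}$.
\item For fixed $I$, the conjugates of $x_{l+s}$ over $\cF_{l-I}$ give a finite subset of $X(\Omega)$. We let $Y_s$ be the top-dimensional part of the Zariski closure of the union of these sets. Then $f(Y_s)=Y_{s-1}$.
\end{itemize}

The locus of $\bz_0$ and the conjugacy class of $Y_0$ are functions of $\omega$ with countably many values. They are Borel, since the vanishing of a polynomial at an ultralimit is an open and closed condition, and in each degree the ideals of the finite sets above stabilize. By \eqref{eq:density}, the space of non-principal ultrafilters carries a shift-invariant probability measure which gives positive mass to the set in \eqref{eq:density}. By Poincar\'e recurrence, we can fix $\omega$ with the following properties. For every $b$, there are infinitely many $s>0$ such that $\bz_{b+s}$ has the same locus as $\bz_b$ and $Y_{b+s}$ is conjugate to $Y_b$. Also, for infinitely many $s<0$, we have $x_{l+s+1}\notin\cF_{l+s}$ for $\omega$-most $l$.

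This has three consequences.

(i) \emph{Every large coordinate of $\bz_b$ is Zariski generic, and $z_b$ is differentially generic.} Indeed, the Zariski closure of a coordinate is periodic and contains a point of a dense orbit. The second alternative in Proposition~\ref{prop:invariant} is impossible. It would give infinitely many points of the orbit which lift to points where a fixed quasi-finite map takes values in $\kk^N$, and such points have bounded height.

(ii) \emph{We may assume that any two large coordinates of $\bz_b$ are jointly Zariski generic.} Their closure $W$ is invariant under some $f_i^c\times f_{i'}^{c'}$ with $c,c'\ge1$, and it dominates both factors. If $W$ is proper, Corollary~\ref{cor:family} shows that its generic fibres are finite. It contains the projection of some $y_l$. Its image under the corresponding pair of iterates then satisfies the conclusion of Theorem~\ref{differential}.

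(iii) \emph{We have $Y_b=X$.} The inequality
$$[\cF_j(x_l):\cF_j]\ge[\cF_j(x_{j+1}):\cF_j]\,[\cF_{j+1}(x_l):\cF_{j+1}]\qquad(j<l)$$
shows that $Y_b$ is infinite. Now use (i) and Corollary~\ref{cor:family}.

It remains to derive a contradiction from (i), (ii) and (iii). A set $\Sigma$ of valuations, depending on $l$, is \emph{negligible} if $\lim_\omega d^l\mu(\Sigma)=0$. ``Almost all'' means outside a negligible set.

Choose standard charts containing $\bz_0$, and let $\cR$ be the differential $K$-algebra generated by its coordinates. It is a domain. Give the $s$-th derivative of a coordinate of a large factor the weight $s$, and that of a coordinate of $\Lambda$ the weight $s+1$. Let $\cR(n,m)$ be spanned by the monomials of weight at most $m$ and of degree at most $n$ in the variables of weight $0$. Differentiation maps $\cR(n,m)$ into $\cR(n,m+1)$.

Let $\cU$ be a dense open subset of the closure of a high jet of $\bz_0$, contained in the charts, over which the closures of the higher jets are iterated affine bundles. Let $T$ be the set of $s>0$ such that $\bz_s$ has the same locus as $\bz_0$. For $s\in T$, an element of $\cR$ can be evaluated at level $l+s$, for $\omega$-most $l$.

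\begin{lemma}\label{lem:gcd}
Let $\Gamma\subset X$ be a prime divisor, and let $\Sigma$ consist of valuations with $\bar x_l\in\Gamma$. Suppose that for all large $s\in T$ there is $\psi_s\in\cR(Cd^s,C)$, with $C$ independent of $s$, such that:
\begin{itemize}
\item[(a)] $\psi_s$ vanishes on no component of the preimage of $f^{-s}(\Gamma)$ in $\cU$;
\item[(b)] the value of $\psi_s$ at level $l+s$ reduces to $0$ at every $\nu\in\Sigma$ at which the jet of order $C+k_0$ at that level is integral in the chosen charts.
\end{itemize}
Then $\Sigma$ is negligible.
\end{lemma}

\begin{proof}
Let $\fa\subset\cR$ be the ideal of the set of infinite jets lying over both $\cU$ and $f^{-s}(\Gamma)$. Let $\fb$ be the ideal of the subset where $\psi_s=0$. Put $\Delta=Cd^s$. After enlarging $C$, the ideal $\fa$ contains a non-zero element of $\cR(\Delta,0)$. By (a), $\psi_s\in\fb$ is not a zero divisor modulo $\fa$.

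Let $D(n,m)$, $D_\fa(n,m)$ and $D_\fb(n,m)$ be the dimensions of $\cR(n,m)$ and of its images modulo $\fa$ and $\fb$. Multiplication by these two elements gives
\begin{align*}
D_\fa(n+\Delta,m)&\le D(n+\Delta,m)-D(n,m),\\
D_\fb(n+\Delta,m+C)&\le D_\fa(n+\Delta,m+C)-D_\fa(n,m).
\end{align*}
Fix a large integer $\lambda$ and take $n=\lambda\Delta$. Summing each inequality over $\lambda$ steps, we get
$$\lambda^2D_\fb(n,m)\le D(3n,m+\lambda C)\le3^MD(n,m+\lambda C),$$
where $M$ is the number of variables of weight $0$. For the last inequality, choose a basis of monomials greedily, for a monomial order refining the degree in these variables. It is closed under lowering their exponents, and dividing the exponents by $3$ and rounding down is at most $3^M$-to-one.

Put $q=\lfloor\lambda^2/3^{M+1}\rfloor$. Since $D(n,m)\le\exp(O(\sqrt m))D(n,0)$, there is an $m$, bounded in terms of $\lambda$ and independently of $s$, with $D(n,m+q+\lambda C)\le2D(n,m)$. Then $qD_\fb(n,m+q)<D(n,m)$.

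Impose successively on $Q\in\cR(n,m)$ the conditions $Q^{(i)}\in\fb$ for $0\le i<q$. By the Leibniz rule, each is $K$-linear on the space defined by the preceding ones, and has codimension at most $D_\fb(n,m+q)$. So there is a solution $Q\ne0$. Its value at level $l+s$ is non-zero for $\omega$-most $l$.

By Lemma~\ref{lem:places}, outside a set of measure $O_\lambda(d^{-l-s})$, the jets in question are integral, their reductions lie over $\cU$, and \eqref{eq:derivative} applies. At the remaining $\nu\in\Sigma$, the values of $Q,\dots,Q^{(q-1)}$ all reduce to $0$. Hence $\nu(Q)>(q-1)\tau(\nu)$. By \eqref{eq:Liouville} and \eqref{eq:sizes},
$$\lim_\omega d^l\mu(\Sigma)\le\frac{O(\lambda)}{q-1}+O_\lambda(d^{-s}).$$
Let $s\to\infty$ and then $\lambda\to\infty$.
\end{proof}

\begin{proposition}\label{prop:position}
Let $b\in\Z$, and let $\Gamma\subset X$ be a prime divisor which is not postcritical. Almost all $\nu$ with $\bar x_{l+b}\in\Gamma$ have the following properties.
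\begin{itemize}
\item[(a)] The point $\bar x_{l+b}$ lies in a prescribed dense open subset of $\Gamma$. At a prescribed level $l+b'$, the other large coordinates reduce into prescribed dense open subsets of their factors.
\item[(b)] The reduction of the $1$-jet of $x_{l+b}$ is transversal to $\Gamma$.
\item[(c)] If $\Gamma=R$, then $\fk\not\subset\bar\cS_{l+b}$.
\end{itemize}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:gcd} holds with $l+b$ in place of $l$, by the same proof, so we take $b=0$. By (i) and (ii), we may shrink $\cU$ so that it is smooth over $J_1X$ and over $X\times X_i$ for every other large factor. We also shrink it as in Proposition~\ref{prop:kernel}. It suffices to give $\psi_s$ in each case.

For (a), take a form which vanishes on the set to be avoided, but not on $\Gamma$ (or not on $X_i$), and pull it back to level $l+s$.

For (b), take a form $\gamma$ vanishing to order one along $\Gamma$, and let $\psi_s$ be the derivative of $\gamma\circ f^s$ in the chart. Since $\Gamma$ is not postcritical, $\gamma\circ f^s$ vanishes to order one along every component of $f^{-s}(\Gamma)$. Smoothness over $J_1X$ gives the required non-vanishing.

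For (c), take a tuple of forms $\eta$ such that $x$ and $\eta(x)$ span the line with direction $\fk$, for general $x\in R$. View $f^s$ as a tuple of forms, and let $\psi_s$ be a general linear combination of the coordinates of $\eta(f^s(x))\wedge df^s(\Lambda)$. The required non-vanishing is Proposition~\ref{prop:kernel}.
\end{proof}

\subsection{The conjugates}
The next proposition is the main step. When we take the valuation of a form at a point, the homogeneous coordinates are scaled to have least valuation $0$.

\begin{proposition}\label{prop:conjugates}
Fix $b\in\Z$ and $i>i_0$, and put $j=l+b-i$. For almost all $\nu$ with $\bar x_{l+b}\in R$, and every extension $\tilde\nu$ of $\nu$ to the algebraic closure of $\cF_J$, the following holds. Every form vanishing on $\Gamma_{i_0}$ has valuation at least $\tau(\nu)$ at every conjugate of $x_{l+b-i_0}$ over $\cF_j$.
\end{proposition}

\begin{proof}
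To ease notation, take $b=0$, and put $k_1=k+e$. We may assume that $\nu$ satisfies Lemma~\ref{lem:places}(a) at order $k_1$ and Proposition~\ref{prop:position}. For each fixed $I$, almost all such $\nu$ are regular from $l$ to $l+I$, by Proposition~\ref{prop:position}(a) and because $R$ is not postcritical. Those which are not regular from $l+I$ to $J$ have measure $O(d^{-l-I})$. So we may assume that $\nu$ is regular from $l$ to $J$.

Let $\gamma$ be a local equation of $\Gamma_i$ at $\bar x_j$, evaluated at $x_j$. By \eqref{eq:local}, transversality and \eqref{eq:derivative}, we have $\nu(\gamma)=e\tau(\nu)$, and $\gamma^{(e)}$ is a unit. The map $f^{i-i_0}$ is \'etale at general points of $\Gamma_{i_0}$. It therefore suffices to show that every conjugate of $x_{l-i_0}$ reduces into $\Gamma_{i_0}$. Let $\Sigma$ be the set of $\nu$ for which this fails.

\emph{Step 1: we have $w_J^k(\nu)\ll w_j^{k_1}(\nu)$.} Lemma~\ref{lem:compare} gives $\bar A_J^k\preceq C\bar A_l^k$. By Lemma~\ref{lem:crossing}, the reduced jet of order $k_1$ at level $j$ determines the reduced jet of order $k$ at level $l$, up to finitely many choices. (In the other factors the maps are \'etale at the reductions.) This is a statement about a fixed constructible correspondence. So each coordinate of the latter jet satisfies a non-zero polynomial equation whose coefficients are polynomials in the former, taken from a finite list. Thus $\bar A_J^k\preceq C\bar A_j^{k_1}$.

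Let $\kappa^p$ be the residue field of $\cF_J^p$. The vector $\bar\xi_J^{p+1}$ generates $\kappa^{p+1}$ over $\kappa^p$. It lies in an affine space over $\kappa^p$ whose direction is the reduction of $\cS_J\oplus T_{v_J}$. Up to a vector over $\kappa^p$, the vector $\bar\xi_j^{p+1}$ is its image under the differential of $y_J\mapsto y_j$. That differential is injective on this direction, by regularity and Proposition~\ref{prop:position}(c). Hence $\bar A_j^{k_1}$ generates $\kappa^{k_1}$ over $\kappa^k$, and
$$w_J^k(\nu)\le\bar H^{a-1}(\bar A_J^k)^{n_k-a}(\bar A_j^{k_1})^{n_{k_1}-n_k}\ll w_j^{k_1}(\nu).$$

\emph{Step 2: passing to a conjugate valuation.} For $\nu\in\Sigma$, choose $\tilde\nu$ and an automorphism $\sigma$ over $\cF_j$ such that $\sigma x_{l-i_0}$ does not reduce into $\Gamma_{i_0}$. Let $\Sigma'$ be the set of all valuations $\nu'$ of $\cF_J^{k_1}$ obtained by normalizing such a valuation $\tilde\nu\circ\sigma$.

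The class $\theta_j^{k_1}$ is defined at level $j$. So, among the extensions $\nu'$ of one valuation of $\cF_j^{k_1}$, the number $\nu'(\gamma)w_j^{k_1}(\nu')$ is proportional to the local degree. Since $x_{l-i_0}$ has at most $d^{Ni}$ conjugates, the extensions in $\Sigma'$ carry a proportion at least $d^{-Ni}$ of the total. By Step~1,
\begin{equation}\label{eq:transfer}
\mu(\Sigma)\ll\sum_{\nu'\in\Sigma'}\nu'(\gamma)\,w_j^{k_1}(\nu').
\end{equation}

At $\nu'\in\Sigma'$, the point $x_{l-i_0}$ reduces to a general point of a component $\Gamma'\ne\Gamma_{i_0}$ of $f^{-(i-i_0)}(\Gamma_i)$. By the choice of $i_0$, the divisor $\Gamma'$ is not postcritical, and none of its images up to $\Gamma_i$ is the image of a critical divisor under $f$. Fix $I$. After removing a negligible set from $\Sigma$, by Proposition~\ref{prop:position}(a), every $\nu'\in\Sigma'$ is regular from $j$ to $l+I$.

Suppose that regularity first fails at a level $j'\ge l+I$. Then one of finitely many equations $g$ of boundaries of strata is non-zero at $y_{j'}$ and reduces to $0$. Its derivative is integral, by Lemma~\ref{lem:compare}. Applying \eqref{eq:derivative} to $\sigma g$ gives $\nu'(g)\ge\nu'(\gamma)/e$. By \eqref{eq:product}, these $\nu'$ contribute $O(d^{-j'})$ to \eqref{eq:transfer}. All the irregular $\nu'$ together contribute $O(d^{-l-I})$.

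\emph{Step 3: the regular conjugates.} If $\nu'$ is regular from $j$ to $J$, Lemma~\ref{lem:compare} gives
$$w_j^{k_1}(\nu')\ll w_J^{k_1}(\nu')+d^{-j}\,\bar H^a(\bar A_J^{k_1}+\bar H)^{n_{k_1}-a-1},$$
where the last term is absent if $n_{k_1}=a$. The divisor $\sum\nu'(\gamma)\nu'$ is $\preceq Cd^{-j}H$. So the last term contributes $O(d^{-2j})$ to \eqref{eq:transfer}.

For the first term, we use the measure $\mu$ attached to the order $k_1$. Since $\gamma^{(e)}$ is a unit, we have $\nu'(\gamma)\le e\tau(\nu')$. The reduced $1$-jet of $x_j$ is tangent to $\Gamma_i$, and $f^{i-i_0}$ is \'etale at the reduction of $x_{l-i_0}$. Hence the reduced $1$-jet of $x_{l-i_0}$ is tangent to $\Gamma'$. By Proposition~\ref{prop:position}(b) at order $k_1$, these $\nu'$ form a negligible set.

We conclude that $\lim_\omega d^l\mu(\Sigma)\ll d^{-I}$, with a constant independent of $I$. So $\Sigma$ is negligible.
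\end{proof}

\subsection{End of the proof}
Let $\Sigma_s$ be the set of $\nu$ with $\bar x_{l+s}\in R$, and put
$$\mu_s:=\lim_\omega d^{l+s}\mu(\Sigma_s).$$
By Proposition~\ref{prop:position}(a), these sets are disjoint up to negligible sets.

\begin{lemma}\label{lem:sum}
The series $\sum_{s\ge0}\mu_s$ converges.
\end{lemma}

\begin{proof}
Fix $b\ge0$. Let $n$ be large, and let $P_1,\dots,P_D$ be a basis of $H^0(X,\mathcal O(n))$. By (iii), there is an $I>i_0$ such that, for $\omega$-most $l$, some conjugates $x^1,\dots,x^D$ of $x_{l+b}$ over $\cF_{l-I}$ satisfy $\det(P_c(x^{c'}))\ne0$. Each conjugate has hyperplane class $d^{-l-b}H_X$. So the determinant lies in a space of height $O(nDd^{-l-b})$.

Fix a form $\gamma$ which vanishes on $\Gamma_{i_0}$ but not on $X$. For $0\le s\le b$, the form $\gamma_s=\gamma\circ f^{b-s+i_0}$ has degree $c_s\asymp d^{b-s}$. By Proposition~\ref{prop:conjugates}, it has valuation at least $\tau(\nu)$ at all the points $x^{c'}$, for almost all $\nu\in\Sigma_s$. Pass to a basis adapted to the filtration by powers of $\gamma_s$. If $n$ is large in terms of $b$, the valuation of the determinant is at least
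$$\tau(\nu)\sum_{m\ge1}h^0(X,\mathcal O(n-mc_s))\ge\tau(\nu)\,\frac{nD}{(N+2)c_s}.$$
Now \eqref{eq:product}, over a Galois closure, gives $\sum_{s=0}^b\mu_s\ll1$, with a constant independent of $b$.
\end{proof}

For $g\in K(X)$, put $\fh_s(g)=\lim_\omega d^{l+s}\fh(\operatorname{span}(1,g(x_{l+s})))$, and let
$$E:=\{g\in K(X):\fh_s(g)\to0\text{ as }s\to\infty\}.$$
This is a field containing $K$. It is algebraically closed in $K(X)$ and stable under $f^*$. By \eqref{eq:sizes}, it is not all of $K(X)$. As $f$ is not virtually fibred, $E=K$. We finish by finding a non-constant element of $E$.

The divisors $(f^i)^*R$ have no common components. They are defined over one finitely generated field, so their classes lie in a finitely generated group, by the Mordell-Weil-N\'eron theorem. Hence some non-constant $g_0\in K(X)$ has a divisor which is a linear combination of them. The functions $g_0,g_0\circ f,\dots,g_0\circ f^N$ are multiplicatively independent modulo $K^\times$, but algebraically dependent. Take a shortest relation
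$$t_0+t_1+\dots+t_m=0$$
among distinct monomials in them, with coefficients in $K^\times$. Then $t_1/t_0\notin K$, and $t_1,\dots,t_m$ are linearly independent over $K$. All their zeros and poles lie in $\bigcup_{i\le i_1}f^{-i}(R)$, for some $i_1$. Everything above holds for each large $k$, so we may assume $k\ge m$.

Evaluate at $x_{l+s}$. By (i), the Wronskian of $t_1,\dots,t_m$ is non-zero for $\omega$-most $l$. Differentiating the relation and using Cramer's rule, we express $t_1/t_0$ as a fixed rational function of the elements $t_c^{(q)}/t_c\in\cF_J^k$ with $q<m$. These elements have poles of order at most $m\tau(\nu)$. Outside the exceptional set of Lemma~\ref{lem:places}(a), they have poles only on $\bigcup_{i\le i_1}\Sigma_{s-i}$. By \eqref{eq:product},
$$\fh_s(t_1/t_0)\ll\sum_{i=0}^{i_1}\mu_{s-i},$$
with a constant independent of $s$. The right side tends to $0$ by Lemma~\ref{lem:sum}. So $t_1/t_0\in E$. This contradiction proves Theorem~\ref{differential}.

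\section{Proof of Theorem~\ref{main} and further remarks}\label{sec:main}

\subsection{Some reductions}
We first pass from $\C$ to a function field.

\begin{lemma}\label{lem:field}
Let $f$ be a polarized endomorphism of a complex variety $X$, and let $\alpha$ have a Zariski dense transcendental orbit. There is a transcendental number which belongs to every algebraically closed subfield of $\C$ over which $(X,f,\alpha)$ has a model.
\end{lemma}

\begin{proof}
The solutions of $f^*L\cong L^{\otimes d}$ form a zero-dimensional subscheme of the Picard scheme. Otherwise $f^*$ would act as $d$ on a non-zero abelian subvariety of $\operatorname{Pic}^0(X)$. By duality, there would be a nef class $M\not\equiv0$ with $f^*M\equiv d^2M$. This contradicts $f^*M\cdot L^{N-1}=d\,M\cdot L^{N-1}$. Hence $L$ descends to every model over an algebraically closed field.

Embed $X$ by the complete linear system of a power of $L$. Choose a projective frame in the orbit, and make it the standard frame. All points of the orbit then have coordinates in every field as in the statement. If these coordinates were all algebraic, then $X$ and the graph of $f$ would be defined over $\overline\Q$, by density.
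\end{proof}

In Theorem~\ref{main}, let $t_i$ be such a number for $(X_i,f_i,\alpha_i)$. Let $K\subset\C$ be an algebraically closed field of finite transcendence degree over which all the data are defined, with transcendence basis $u_1,\dots,u_m$. For suitable integers $c_j$, the derivation $\partial/\partial u_1+\sum_{j\ge2}c_j\partial/\partial u_j$ kills no $t_i$. Let $\kk$ be the algebraic closure of $\Q(u_2-c_2u_1,\dots,u_m-c_mu_1)$. Then $K$ is the algebraic closure of $\kk(u_1)$, and no triple has a model over $\kk$.

Gauthier and Vigny \cite[Theorem~A and its corollary]{GV} proved that, for a non-isotrivial polarized endomorphism over a function field of characteristic $0$, a point of canonical height zero is mapped by an iterate into a proper invariant subvariety. For an isotrivial endomorphism, the points of height zero are the constant points. Since the orbits are dense, every $\alpha_i$ therefore has positive canonical height over $\kk$. So it suffices to prove Theorem~\ref{main} under the hypotheses of Theorem~\ref{differential}.

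\subsection{Proof of Theorem~\ref{main}}
Part (a), and with it the case $r=1$, is contained in Theorem~\ref{differential}. We argue by induction on $r$, and we may assume that $V$ is proper.

Consider the subsets of $\N_0^r$ defined by fixing one $n_i$, or by requiring two coordinates of the point to lie on a variety $W$ as in Theorem~\ref{differential}. There are countably many of them. Finitely many of them cover $S$. Otherwise we could choose a sequence in $S$ which eventually leaves each one, contrary to Theorem~\ref{differential}. The sets of the first kind are handled by induction.

Now let $W\subset X_1\times X_2$ be invariant under $f_1^c\times f_2^{c'}$. Comparing topological degrees gives $d_1^c=d_2^{c'}$. Both polarizations are big on $W$, so the two heights are comparable outside a proper closed subset of $W$. By (a), this subset contains only finitely many pairs of orbit points. Hence $d_1^{n_1}\asymp d_2^{n_2}$ whenever $(f_1^{n_1}(\alpha_1),f_2^{n_2}(\alpha_2))\in W$. Since $W$ is invariant, these pairs $(n_1,n_2)$ form a finite set together with finitely many progressions $\boldsymbol\ell+\N_0(c,c')$.

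Each progression lifts to an orbit of the polarized endomorphism induced on the normalization of $W$. This orbit has positive height, and it is dense by (a). The endomorphism is not virtually fibred, because $f_1$ is not. It is not postcritically finite either. Indeed, for large $s$ and $m-s$, the map $W\to X_1$ is \'etale over the generic points of $f_1^{-s}(R)$ and of $\Gamma_{m-s}$, so the ramification in \eqref{eq:local} lifts to $W$. We may thus replace the first two factors by the normalization of $W$ and apply the induction hypothesis. This gives the description of $S$.

In (b), any one of the $n_i$ determines the others, so each piece of $S$ has at most one non-zero generator. Suppose that $S$ is infinite. Apply Theorem~\ref{differential} to two of the maps and the diagonal. The resulting $W$ contains infinitely many diagonal points with coordinates in an orbit. By (a), it contains the diagonal, and by dimension it equals the diagonal. Its invariance says that the two maps have a common iterate. This holds for each pair, so all the maps have a common iterate. \qed

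\subsection{Further remarks}
We end with a criterion on projective space. A subset $E$ is \emph{totally invariant} if $f^{-1}(E)=E$.

\begin{proposition}\label{prop:general}
Let $N,d\ge2$, and let $f$ be an endomorphism of $\bP^N_\C$ of degree $d$. Suppose that no critical divisor is preperiodic, and that no non-empty proper closed subset is totally invariant. Then $f$ is not exceptional. These hypotheses hold on a dense Zariski open set of endomorphisms of degree $d$.
\end{proposition}

\begin{proof}
Both hypotheses pass to iterates. Suppose that $F=f^p$ preserves a fibration on a cover. The tangent space $\mathcal T$ to the fibre at the generic point $z$ is algebraic over $\C(z)$. Let $X'$ be the normalization of $\bP^N$ in $\C(z,\mathcal T)=\C(z,dF\,\mathcal T)$. Comparing degrees, $X'$ is the normalized pullback of $X'\to\bP^N$ by $F$. So the branch divisor $B$ satisfies $F(B)\subseteq B$, and each component of $F^{-1}(B)$ is critical or lies in $B$. These components are preperiodic, so they are not critical. Thus $B$ is totally invariant, hence empty, and $X'=\bP^N$.

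The fibration is now a rational map $\varphi$ from $\bP^N$ to the normalization of a subvariety of a Chow variety. Pushing forward cycles gives a morphism $g$ with $\varphi\circ F=g\circ\varphi$. The indeterminacy locus $E$ of $\varphi$ is not empty. Since $F$ is flat, $F^{-1}(E)\subseteq E$. The sets $F^{-n}(E)$ stabilize at a non-empty totally invariant set, a contradiction.

For general $f$, with homogeneous lift $\tilde f$, the set $\{(x,v)\in\bP^N\times\bP^N:d\tilde f_x(v)=0\}$ is irreducible by Bertini's theorem. So there is only one critical divisor. It is not preperiodic for general $f$, because the postcritically finite maps lie in a proper closed subset, by a theorem of Gauthier, Taflin and Vigny \cite[Theorem~B]{GTV}.

Finally, suppose that $f$ has a non-empty proper totally invariant closed set. In a cycle of its components, take one of least degree. The local degree of $f^m$ along it is at least $d^m$. Fix $m$ with $d^m>2^NN!$. The condition that all local degrees of $f^m$ be at most $2^NN!$ is Zariski open. As in \cite[Section~2.2]{YZ}, it holds for the $N$-th symmetric power of a Latt\`es map of degree $d$ obtained from an elliptic curve modulo $\pm1$. So it holds for general $f$.
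\end{proof}

\end{document}
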